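# Refuting dense random $k$-SAT with bounded-width DNFs: the threshold is $n^{k-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The proof system $\mathrm{Res}(t)$ extends resolution by allowing each line to be a $t$-DNF. It has polynomial-size refutations of random 3SAT with $n^2/\log n$ clauses, while the known lower bounds stop at $n^{1+1/(4t^2+2)}$ clauses. We ask:

> *How dense must a random formula be before $\mathrm{Res}(t)$ can refute it efficiently?*

We determine the exponent for every constant $t\ge2$.

1. **Random formulas.** For all $k\ge3$ and $\varepsilon>0$, random $k$SAT with at most $n^{k-1-\varepsilon}$ clauses requires $\mathrm{Res}(t)$ refutations of size $\exp(n^{\Omega(1)})$. The exponent $k-1$ is optimal.
2. **Arbitrary signings.** The bound holds for all choices of negations simultaneously. It follows from a lower bound for every locally sparse $k$-CNF that does not depend on the number of variables.

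## 1 Introduction

Random constraint satisfaction problems are the standard average-case test for methods of proving unsatisfiability. Refutation gets easier as clauses are added, so each method has a density at which it starts to succeed. Comparing these thresholds tells us which kinds of reasoning help on typical instances.

Take a random 3SAT formula with $n$ variables and $m=\Delta n$ clauses. It is unsatisfiable with high probability once $\Delta$ is a large constant. Spectral algorithms refute it at $m\approx n^{3/2}$ [FO07, AOW15], and backtracking refutes it at $m\approx n^2/\log n$ [BKPS02].

Backtracking produces resolution proofs. The next systems in the hierarchy leading to bounded-depth Frege are Krajíček's $\mathrm{Res}(t)$ [Kra01], each exponentially stronger than the last [SBI04]. For $\mathrm{Res}(2)$, the recent lower bound of Carenini [Car26] reaches only $m=n^{19/18-\varepsilon}$. This leaves room for $\mathrm{Res}(t)$ to match, or even beat, the spectral algorithms.

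> *Does reasoning with bounded-width DNFs refute random formulas at any polynomially smaller density than backtracking does?*

The answer is no.

**Theorem 1.1 (Informal).** *For every constant $t\ge2$, random 3SAT with $n^{2-\varepsilon}$ clauses requires $\mathrm{Res}(t)$ refutations of size $\exp(n^{\Omega(1)})$.*

### 1.1 Our contributions

A clause is *inside* a set $X$ of variables if all its variables belong to $X$. Let $e(X)$ be the number of clauses inside $X$.

**Definition 1.2.** A CNF is *$(R,\gamma)$-sparse* if $(1+\gamma)e(X)\le|X|$ whenever $|X|\le R$.

**Theorem 1.3.** *For all $k\ge3$, $t\ge2$ and $\gamma>0$ there is $c>0$ such that, for all large $R$, every $\mathrm{Res}(t)$ refutation of an $(R,\gamma)$-sparse $k$-CNF has size at least $2^{R^c}$.*

**Corollary 1.4.** *Fix $k\ge3$, $t\ge2$ and $\varepsilon>0$. Let $H$ consist of $m\le n^{k-1-\varepsilon}$ independent uniformly random $k$-subsets of $[n]$. With high probability, every $k$-CNF obtained by choosing negations on $H$ requires $\mathrm{Res}(t)$ refutations of size $\exp(n^{\Omega(1)})$.*

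**Remark 1.5.** Random $k$SAT has resolution refutations of size $2^{O(n/\Delta^{1/(k-2)})}n^{O(1)}$ with high probability [BKPS02]. This is polynomial at $m=n^{k-1}$, so the range in Corollary 1.4 is optimal. For a concrete case, take $k=3$ and $m=n^{1.9}$. A polynomial-time spectral algorithm refutes the formula, yet every fixed level of the $\mathrm{Res}(t)$ hierarchy needs exponential size.

Our argument shares an observation with the work of Hsieh, Mohanty and Xu [HMX21]. Fixing a set of variables leaves an *induced instance* whose hypergraph depends on the set but not on the values. One statement about that hypergraph therefore covers all assignments to the set, with no need to enumerate them. They apply this to sets of size just above $n/\Delta^{1/(k-2)}$, where the induced instance is rigid, to certify that solutions are few. We apply it to smaller sets, where the induced instance is flexible whatever the fixed values are. This lets us plan how to satisfy it before those values are chosen.

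We build an adversary that walks backwards through a refutation, holding a small partial assignment under which the current line is false. The difficulty is that it must keep forgetting variables. There are three ingredients.

**Kernels.** Every $t$-DNF has a small set of variables that is enough to remember, provided the assignment passes certain tests. A test is a large family of disjoint small patterns, and it is passed if some pattern appears in the assignment (Section 3). Freshly sampled values pass with overwhelming probability (Section 4).

**Splitting.** Values fixed earlier can make a pattern impossible without assigning any of its variables. To prevent this, we split the pattern into a demand on the earlier variables and a demand on the later ones, each of smaller dimension. The split is valid for every assignment to the variables fixed in between. We can therefore list all the resulting tests before the relevant values are sampled (Section 5).

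**A schedule.** A refutation can bias an assignment by repeatedly requesting a variable until it gets the value it wants. We schedule the sampling so that the remembered values always come from few samples, each filtered few times (Section 6).

### 1.2 Context and related work

**Random formulas in resolution.** Chvátal and Szemerédi [CS88] proved the first exponential lower bound. The size–width method reaches $n^{3/2-\varepsilon}$ clauses for 3SAT [BW01, Ben01]. For tree-like resolution, Ben-Sasson and Galesi [BG03] reached $n^{2-\varepsilon}$ by matching clauses to variables, as we also do. The upper bound of [BKPS02] fixes enough variables to leave an unsatisfiable 2SAT instance, and is an earlier appearance of the scale $n/\Delta^{1/(k-2)}$.

**Random formulas in $\mathrm{Res}(t)$.** Lower bounds were proved for $t=2$ in [ABE02], for clause width $\Theta(t^2)$ in [SBI04], and for 3SAT at constant density in [Ale11]. Sofronova and Sokolov [SS25] reached higher densities and $t=O(\sqrt{\log n})$ for large constant clause width. The closest result to ours is [Car26], which handles 3SAT with $n^{1+\varepsilon}$ clauses for fixed $t$ and $\varepsilon<1/(4t^2+2)$. Several of these works allow $t$ to grow at low density, which we do not.

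**Formulas with many variables.** The usual approach applies one restriction to the whole proof. At high density so few variables can be fixed that a typical line is untouched. A similar obstacle for the weak pigeonhole principle in resolution was overcome in [Raz04, Razb04, dRNRS25] by different methods.

**Borrowed tools.** Our dimension function is Hrushovski's [Hru93], and closures of this kind were used in proof complexity in [AR03]. The cells of Section 4 are a form of the tree matchings of [BBG+17, Rob17]. The schedule combines a potential in the style of Erdős and Selfridge [ES73] with the periodic rebuilding of Bentley and Saxe [BS80].

### 1.3 Table of results

| Formula | Number of clauses | $\mathrm{Res}(t)$ size, fixed $t\ge2$ | Source |
|---|---|---|---|
| Random 3SAT | $\le n^{1+1/(4t^2+2)-\varepsilon}$ | exponential | [Car26] |
| Random 3SAT, any signing | $\le n^{2-\varepsilon}$ | $\exp(n^{\Omega(1)})$ | Corollary 1.4 |
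| Random $k$SAT, any signing | $\le n^{k-1-\varepsilon}$ | $\exp(n^{\Omega(1)})$ | Corollary 1.4 |
| Random $k$SAT | $\ge n^{k-1}/\log^{k-2}n$ | $n^{O(1)}$ | [BKPS02] |

### 1.4 Open directions

**The size exponent.** Our constant $c$ is small, so the size below the threshold is not determined.

**Question 1.6.** Is the correct bound $\exp\big((n/\Delta^{1/(k-2)})^{1-o(1)}\big)$?

**Wider terms.** Our losses grow quickly with $t$.

**Question 1.7.** Does $\mathrm{Res}(\log n)$ have quasipolynomial refutations of random 3SAT with $n^{3/2+\varepsilon}$ clauses?

## 2 Preliminaries

Implicit constants may depend on $k,t,\gamma$ and on any constant $C$ in the statement at hand. The parameter $q$ is always sufficiently large.

### 2.1 DNF resolution

A *pattern* is a partial assignment. In set operations it stands for its domain. An assignment *realizes* a pattern if it extends it. We identify a consistent term with the pattern that makes it true.

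A $\mathrm{Res}(t)$ refutation derives the empty DNF from the clauses of the formula and the axioms $x\vee\neg x$. All terms have at most $t$ literals. The rules are:

- from $A$ infer $A\vee B$;
- from $A\vee\ell_1,\dots,A\vee\ell_j$ infer $A\vee\bigwedge_i\ell_i$;
- from $A\vee\bigwedge_i\ell_i$ infer $A\vee\ell_1$;
- from $A\vee\bigwedge_i\ell_i$ and $B\vee\bigvee_i\neg\ell_i$ infer $A\vee B$.

The variables of the $\ell_i$ are the *active variables* of the inference. *Size* is the number of lines plus the number of term occurrences. On $n$ variables this is within a factor $n^{O(t)}$ of the number of lines.

### 2.2 Sparsity and closure

**Lemma 2.1.** *For $0<\varepsilon\le1$, the hypergraph of Corollary 1.4 is $(n^{\varepsilon/2k},\varepsilon/4)$-sparse with high probability.*

*Proof.* For $v\le n^{\varepsilon/2k}$, a given $v$-set contains at least $j$ edges with probability at most $(m(v/n)^k)^j\le n^{-(1+\varepsilon/2)j}$. Take the least $j>v/(1+\varepsilon/4)$ and sum over the at most $n^v$ sets. The total is at most $\sum_{v\ge1}n^{-\varepsilon v/5}=o(1)$. ∎

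So Corollary 1.4 follows from Theorem 1.3. From now on, fix an $(R,\gamma)$-sparse $k$-CNF. **All sets of variables that we construct have size at most $\sqrt R$**; this is checked in Section 6.2.

Fix $\beta=1/B$ with $B$ an integer and $6\beta\le\min(\gamma,1)$. For $\lambda=1,\dots,6$ put
$$\delta_\lambda(X)=|X|-(1+\lambda\beta)\,e(X).$$
If $\mathrm{cr}(X,Y)$ counts the clauses inside $X\cup Y$ but inside neither $X$ nor $Y$, then
$$\delta_\lambda(X\cup Y)+\delta_\lambda(X\cap Y)=\delta_\lambda(X)+\delta_\lambda(Y)-(1+\lambda\beta)\,\mathrm{cr}(X,Y).\tag{1}$$
Call $X$ *$\lambda$-closed* if $\delta_\lambda(Y)\ge\delta_\lambda(X)$ for all $Y\supseteq X$ with $|Y|\le R$. By sparsity, $\emptyset$ is 6-closed.

**Lemma 2.2.** *Let $\lambda\le5$.*

(a) *If $X$ is $(\lambda+1)$-closed, $X\subseteq Y$ and $|Y|\le R$, then $\delta_\lambda(Y)-\delta_\lambda(X)\ge\frac\beta2|Y\setminus X|$. In particular, $X$ is $\lambda$-closed.*

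(b) *Every set $A$ has a smallest $\lambda$-closed superset $\mathrm{cl}_\lambda(A)$. It is the smallest minimizer of $\delta_\lambda$ among supersets of $A$ of size at most $R$.*

(c) *If $X$ is $(\lambda+1)$-closed, then $|\mathrm{cl}_\lambda(X\cup A)\setminus X|\le2|A|/\beta$.*

*Proof.* For (a), substitute $e(Y)-e(X)\le|Y\setminus X|/(1+(\lambda+1)\beta)$.

For (b), let $V$ be a minimizer of least size. It is $\lambda$-closed, and $|V|\le2|A|/\beta$ by (a) with $X=\emptyset$. If $U\supseteq A$ is $\lambda$-closed, then (1) gives $\delta_\lambda(V\cap U)\le\delta_\lambda(V)$, so $V\subseteq U$.

For (c), combine (a) with $\delta_\lambda(\mathrm{cl}_\lambda(X\cup A))\le\delta_\lambda(X)+|A|$. ∎

By (b), intersections of $\lambda$-closed sets are $\lambda$-closed. We omit $\lambda$ when it equals 1.

### 2.3 Induced instances

For $X\subseteq Y$, the *induced instance* $Y/X$ consists of the clauses inside $Y$ but not inside $X$, with their variables in $X$ removed. A *state* is a pair $(X,\sigma)$, where $X$ is closed and $\sigma$ is an assignment to $X$ satisfying all clauses inside $X$.

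**Lemma 2.3.** *If $X$ is closed, any $j$ clauses of $Y/X$ contain at least $(1+\beta)j$ variables. Hence the clauses of $Y/X$ can be matched to distinct variables of $Y\setminus X$.*

*Proof.* Add the variables of these clauses to $X$ and use closedness. Then apply Hall's theorem. ∎

The *matching values* set each matched variable to satisfy its clause, and the other variables arbitrarily. For closed $Y$ they extend *every* state on $X$ to a state on $Y$. This resembles the observation in [HMX21].

A pattern $P$ is *feasible* over a state $(X,\sigma)$ if some state extends both $\sigma$ and $P$. By extending and then restricting, that state can be taken on any closed superset of $X\cup P$. A state *kills* a DNF if none of its terms is feasible.

**Observation 2.4.** Killing is preserved when a state is extended. No state kills a clause of the formula or an axiom. If a state kills the conclusion of an inference and assigns its active variables, then it kills a premise, as one sees by inspecting the four rules.

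### 2.4 Dimension

Put $d(A)=\delta(\mathrm{cl}(A))$ and $d(P\mid Y)=d(P\cup Y)-d(Y)$. By (1) and Lemma 2.2(b), $d$ is monotone and submodular. So $d(P\mid Y)$ is a multiple of $\beta$ in $[0,|P|]$, and it can only decrease as $Y$ grows.

For closed $Y$ we define:

- $N(P/Y)=\mathrm{cl}(Y\cup P)\setminus Y$;
- $E(P/Y)$, the set of clauses inside $\mathrm{cl}(Y\cup P)$ but not inside $Y$;
- the *contacts* $\Gamma(P/Y)$, the variables of $Y$ that lie in $P$ or in a clause of $E(P/Y)$.

Thus $d(P\mid Y)=|N(P/Y)|-(1+\beta)|E(P/Y)|$.

Families of sets are indexed, so repetitions are allowed. A family $P_1,P_2,\dots$ is *independent over $Y$* if $d(\bigcup_jP_j\mid Y)=\sum_jd(P_j\mid Y)$. Equivalently, $d(P_j\mid Y\cup P_{<j})=d(P_j\mid Y)$ for all $j$, where $P_{<j}=\bigcup_{i<j}P_i$. Subfamilies of an independent family are independent.

**Lemma 2.5.** *Let $Y$ be 2-closed and let $Y'\supseteq Y$ be closed.*

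(a) *$N(P/Y)$, $E(P/Y)$ and $\Gamma(P/Y)$ have size $O(|P|)$. Also $d(P\mid Y)>0$ unless $P\subseteq Y$.*

(b) *$d(P\mid Y')=d(P\mid Y)$ if and only if $\Gamma(P/Y')\subseteq Y$. In that case $N$, $E$ and $\Gamma$ are the same over $Y$ and $Y'$.*

(c) *If a family is independent over $Y$, the sets $N(P/Y)$ are disjoint and $Y\cup\bigcup_PN(P/Y)$ is closed. Each clause inside this union is inside $Y$ or belongs to exactly one $E(P/Y)$.*

(d) *From a family independent over $Y$ one can delete at most $|Y'\setminus Y|/\beta$ members so that the rest are independent over $Y'$ and satisfy $d(P\mid Y')=d(P\mid Y)$.*

*Proof.* Part (a) follows from Lemmas 2.2 and 2.3.

For (b), let $N'=N(P/Y')$. If $\Gamma(P/Y')\subseteq Y$, then $Y\cup N'$ contains $P$ and all of $E(P/Y')$. This gives $d(P\mid Y)\le d(P\mid Y')$, and hence equality.

Conversely, let $V=\mathrm{cl}(Y\cup P)$. By (1),
$$d(P\mid Y')\le\delta(V\cup Y')-\delta(Y')=\delta(V)-\delta(V\cap Y')-(1+\beta)\,\mathrm{cr}(V,Y')\le d(P\mid Y).$$
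Suppose equality holds. Then $\mathrm{cr}(V,Y')=0$, and $V\cap Y'=Y$ by Lemma 2.2(a). Also $V\cup Y'$ is a minimizer, so $N'\subseteq V$. It follows that $\Gamma(P/Y')\subseteq Y$. Then $Y\cup N'$ is a minimizer contained in $V$, so it equals $V$. The claims about $E$ and $\Gamma$ follow.

For (c), add the members one at a time and apply (b) with $Y'=\mathrm{cl}(Y\cup P_{<j})$.

For (d), the numbers $d(P_j\mid Y)-d(P_j\mid Y'\cup P_{<j})$ are nonnegative multiples of $\beta$. Their sum is $d(\bigcup_jP_j\mid Y)-d(\bigcup_jP_j\mid Y')\le|Y'\setminus Y|$. Keep the members for which the number is zero. ∎

The next lemma plays the role of the sunflower lemma for this notion of independence.

**Lemma 2.6 (Regularization).** *For every $C$ there is $C'$ as follows. Let $X$ be 3-closed and $|Z|\le C$. Given $q^{C'}$ sets of size at most $C$, there are $Z'\supseteq Z$ with $|Z'|\le C'$ and $q$ of the sets that are independent, and of equal dimension, over $\mathrm{cl}_2(X\cup Z')$.*

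*Proof.* Let $Y=\mathrm{cl}_2(X\cup Z)$. Losing a constant factor, assume that all the sets have dimension $D$ over $Y$. Take a maximal independent subfamily. If it has at least $q$ members we are done; this is always so when $D=0$.

Otherwise let $Y'$ be the 2-closure of $X$, $Z$ and that subfamily. Then $|Y'\setminus X|=O(q)$, and every other set $P$ has $d(P\mid Y')<D$. There are $q^{O(1)}$ possibilities for $\Gamma(P/Y')\setminus X$. Keep the sets with the most common one, and add it to $Z$. By Lemma 2.5(b), these sets have dimension less than $D$ over the new $\mathrm{cl}_2(X\cup Z)$. This step can occur at most $C/\beta$ times. ∎

## 3 Kernels of DNFs

We first define the tests. A test is a family of patterns that can hold simultaneously, without depending heavily on any variable outside a small core.

**Definition 3.1.** A *$C$-system* over a state $(X,\sigma)$ is a pair $(\mathcal P,\rho)$. Here $\mathcal P$ is a family of disjoint, possibly empty, patterns outside $X$, and $\rho$ is a pattern called the *core*. All of these have size at most $C$.

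We require a *witness*. This is a state $(V,\xi)$ extending $\sigma$ and all of $\mathcal P$, together with a *supporter* for each clause inside $V$, that is, a variable satisfying the clause under $\xi$. Each variable must support at most $C$ clauses unless it is *trusted*. A variable is trusted if it lies in $X$, or if it lies in $\rho$ and $\xi$ agrees with $\rho$ on it.

The system has *dimension at most $D$* if some $Z$ with $|Z|\le C$ satisfies $d(P\mid\mathrm{cl}_2(X\cup Z))\le D$ for all $P\in\mathcal P$.

**Observation 3.2.** A witness can be moved to any closed set $W$ containing $X$ and the patterns: extend it by matching values and then restrict. In particular, $(\mathcal P,\rho|_W)$ is also a $C$-system. Deleting patterns, or enlarging the core up to size $C$, also preserves the definition.

**Lemma 3.3 (Kernel).** *There is a constant $C_0$ as follows. For every $q$, each $t$-DNF $G$ has a set $U_G$ of $q^{O(1)}$ variables and a list of pairs $(\mathcal P,\rho)$. There are $O(1)$ pairs per term, and each has $q$ patterns, all inside $U_G$.*

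*Suppose that a state $(X,\sigma)$ with $U_G\subseteq X$ neither kills $G$ nor realizes a term of $G$. Then some listed pair is a $C_0$-system over the empty state, of dimension at most $t$, such that $\sigma$ realizes its core but none of its patterns.*

*Proof.* Call a family of terms *homogeneous* if there is a 2-closed $Y$ of bounded size with two properties: the terms are independent over $Y$, and over each state on $Y$ they are either all feasible or all infeasible. By Lemma 2.6 with $X=\emptyset$ and the pigeonhole principle, for a suitable size bound any $q^{O(1)}$ terms contain a homogeneous family of size $q+1$.

Scan the consistent terms of $G$. Keep a term $\tau$ unless it forms a homogeneous family with $q$ terms $\tau_1,\dots,\tau_q$ already kept. At most $q^{O(1)}$ terms are kept. Let $U_G$ be their set of variables.

For each rejected $\tau$, fix such a family and its set $Y$. Let $\mathcal P$ consist of the patterns $\tau_i\setminus Y$, which are disjoint by Lemma 2.5(c). List $(\mathcal P,\rho)$ for every pattern $\rho$ inside $Y$.

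Now let $\tau$ be feasible over $(X,\sigma)$. It was rejected, since otherwise $\sigma$ would realize it. Extend $\sigma$ and $\tau$ to a state covering $Y$, and let $\rho'$ be its restriction to $Y$. By homogeneity, every $\tau_i$ is feasible over $(Y,\rho')$.

By Lemma 2.5(c), the corresponding extensions to the sets $N(\tau_i/Y)$ combine into one state. In it, each variable outside $Y$ lies in $O(1)$ clauses. So $(\mathcal P,\rho')$ is a $C_0$-system, and by Observation 3.2 so is $(\mathcal P,\rho'|_X)$. The assignment $\sigma$ realizes $\rho'|_X$. If it realized $\tau_i\setminus Y$, it would realize $\tau_i$. ∎

## 4 Sampling an induced instance

A *layer* is a pair $X\subseteq X'$ of 3-closed sets such that each variable of $X'\setminus X$ lies in at most $4k/\beta$ clauses inside $X'$. This section proves the following.

**Lemma 4.1 (Sampling).** *Given a layer $X\subseteq X'$ and a state $(X,\sigma)$, there is a distribution on its extensions to states on $X'$ with this property. For any $q$ disjoint patterns inside $X'\setminus X$, each of size at most $C$ and feasible over $(X,\sigma)$, at least $\Omega(q)$ are realized with probability $1-e^{-\Omega(q)}$.*

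We first cut the induced instance into pieces of bounded size.

**Lemma 4.2 (Cells).** *Let $X$ be closed. The set $X'\setminus X$ can be partitioned into cells of size at most $2B+2$, and each clause of $X'/X$ given to one cell, so that the following holds. For every variable $x$ of a cell, the clauses of that cell can be matched into its variables other than $x$.*

*Proof.* By Lemma 2.3 and Hall's theorem, there is an integral flow in which each clause sends $B+1$ units to its variables and each variable receives at most $B$. Cancel cycles so that the support is a forest. Root each tree at a variable. Every clause has a child, since its parent cannot absorb $B+1$ units.

Turn each clause into an edge between two of its variables. Use two children if it has at least two, and otherwise use its child and its parent. These edges form a forest, and the cells are its components. Orienting a component away from $x$ gives the required matching.

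To bound the size, let $f(x)$ be the flow that $x$ receives from its parent clause, with $f(x)=0$ at a root. Let $m(x)$ count $x$ and the variables reachable from it downwards through one-child clauses. We claim that $m(x)\le B+1-f(x)$.

A one-child clause below $x$ that sends $g$ units to $x$ has a child $x'$ with $f(x')=B+1-g$. By induction $m(x')\le g$. These values $g$ sum to at most $B-f(x)$, which proves the claim. Finally, a cell is one such downward set, or two of them joined by an edge. ∎

*Proof of Lemma 4.1.* Give each variable of $X'\setminus X$ an independent uniform *proposal*. Call a set of cells *self-sufficient* if $\sigma$ and the proposals on those cells satisfy all clauses given to them. Unions of self-sufficient sets are self-sufficient. Use the proposals on the largest such set, and matching values on each other cell. The result is always a state.

Fix one of the patterns $P$ and let $N=N(P/X)$. Choose a state on $X\cup N$ extending $\sigma$ and $P$. Every variable of $N$ is connected to $P$ through clauses of $E(P/X)$ and variables of $N$. Indeed, a component missing $P$ contributes nonnegatively to $\delta$, so it is absent from the smallest minimizer.

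Start with the $O(1)$ cells meeting $N$. Consider their clauses that are not inside $X\cup N$, and take a maximum matching of these into the cells' variables outside $N$.

Suppose a clause is unmatched. Hall's condition holds in $X'/(X\cup N)$, so an alternating path from it reaches a clause with a variable $x$ in a new cell. Augment along this path to $x$, add the new cell, and match its clauses avoiding $x$. The number of unmatched clauses drops by one.

After $O(1)$ steps we have $O(1)$ cells and values on them that realize $P$ and make them self-sufficient. The proposals equal these values with probability $\Omega(1)$, and then $P$ is realized.

The cells used for $P$ lie within bounded distance of $P$ in the induced instance, which has bounded degree. So they meet the cells used for only $O(1)$ other patterns. Choose $\Omega(q)$ patterns whose sets of cells are disjoint, and apply the Chernoff bound. ∎

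Any extension can be made in a few layers.

**Lemma 4.3.** *If $X\subseteq K$, with $X$ 4-closed and $K$ 3-closed, then there is a chain of at most $1+\log_2R$ layers from $X$ to $K$.*

*Proof.* The instance $K/X$ has at most $|K\setminus X|$ clauses. So the set $A$ of its variables lying in more than $4k/\beta$ clauses has size at most $\beta|K\setminus X|/4$. Put $K'=\mathrm{cl}_3(X\cup A)$. Then $K'\subseteq K$ is a layer, and $|K'\setminus X|\le|K\setminus X|/2$ by Lemma 2.2(c). Recurse on $K'$. ∎

## 5 Splitting a system

As the assigned set grows, it eventually interferes with the patterns of a system. We catch many patterns at the first step where this happens, and divide each into a lower and an upper part.

**Definition 5.1.** Let $(\mathcal P,\rho)$ be given over a state $(X,\sigma)$, and let $X\subseteq X'\subseteq X''$ be closed. A *$(C',D)$-splitting at $(X',X'')$* is a subfamily of patterns $P$ disjoint from $X'$, with disjoint patterns $P^\downarrow$ inside $X''\setminus X'$. Each $P^\downarrow$ has size at most $C'$ and extends $P|_{X''}$. Write $P^\uparrow=P\setminus X''$.

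We require the following for **every** state $\sigma^*$ that covers $X''$ and extends $\sigma$ and $\rho$.

- The *lower family* $\{P^\downarrow\}$, with core $\rho|_{X''}$, is a $C'$-system over $(X',\sigma^*|_{X'})$.
- The *upper family* $\{P^\uparrow:\sigma^*\text{ realizes }P^\downarrow\}$, with core $\rho$, is a $C'$-system over $(X'',\sigma^*|_{X''})$ of dimension at most $D-\beta$.

The splitting is *proper* if the lower family also has dimension at most $D-\beta$.

An assignment that realizes both $P^\downarrow$ and $P^\uparrow$ realizes $P$.

**Lemma 5.2 (Splitting).** *For every $C$ there is $C'\ge C$ as follows. Let $X_0\subseteq\dots\subseteq X_r$ be 3-closed, with $r\le q$. Let $(\mathcal P,\rho)$ be a $C$-system over $(X_0,\sigma)$ of dimension at most $D$, with at least $q^{C'}$ patterns, each meeting $X_r$.*

*Then for some $i\ge1$ there is a $(C',D)$-splitting at $(X_{i-1},X_i)$ with $q$ patterns. It is proper if none of them lies inside $X_i$.*

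For a set $Z$ of bounded size, write $Y_j=\mathrm{cl}_2(X_j\cup Z)$. Note that $|Y_j\setminus X_j|=O(1)$. We first locate the index $i$.

**Lemma 5.3.** *Under these hypotheses there are a bounded set $Z$ containing the core, an index $i\ge1$, numbers $D_1<D_0\le D$, and $2q$ patterns that are independent over both $Y_{i-1}$ and $Y_i$ and satisfy*
$$d(P\mid Y_0)=d(P\mid Y_{i-1})=D_0,\qquad d(P\mid Y_i)=D_1.$$

*Proof.* We enlarge $Z$ and pass to a subfamily a bounded number of times. Each time the family shrinks at most polynomially, which the choice of $C'$ absorbs.

Initially let $Z$ contain the core and the set certifying dimension at most $D$. Apply Lemma 2.6 at $X_r$ and put $j=r$.

A *stage* starts with a family independent over $Y_j$, of common dimension $D'$. By the Erdős–Rado sunflower lemma, pass to a subfamily whose contact sets $\Gamma(P/Y_j)$ form a sunflower. Add its common part and $Y_j\setminus X_j$ to $Z$. This does not change $Y_j$.

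The sets $\Gamma(P/Y_j)\setminus Z$ are now disjoint subsets of $X_j$. Losing a factor $r+1$, assume that the least $i$ with $\Gamma(P/Y_j)\setminus Z\subseteq X_i$ is the same for all $P$. By Lemma 2.5(b), $d(P\mid Y_i)=D'$. If $i=0$, stop.

Otherwise each $P$ has a contact $x_P\in X_i\setminus X_{i-1}$, and these contacts are distinct. Apply Lemma 2.6 at $X_{i-1}$. This gives $Z^*\supseteq Z$, corresponding sets $Y^*_0,\dots,Y^*_r$, and a common dimension $D^*$ over $Y^*_{i-1}$.

By Lemma 2.5(d) and (b), all but $O(1)$ patterns have $d(P\mid Y_j^*)=D'$ and $x_P\in\Gamma(P/Y_j^*)$. All but $O(1)$ have $x_P\notin Y^*_{i-1}$. Applying Lemma 2.5(b) to $Y^*_{i-1}\subseteq Y^*_j$ gives $D^*>D'$. Also $d(P\mid Y^*_i)\le D'$ for every remaining $P$. Start the next stage with $Z^*$ and $j=i-1$.

The common dimension rises by at least $\beta$ per stage, so the number of stages is bounded. We do not stop in the first stage, because the patterns are disjoint and each has one of its own variables as a contact in $X_r\setminus X_0$.

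When we stop, let $i$ be the index found in the preceding stage. The family is independent over $Y_{i-1}$, and
$$d(P\mid Y_0)=d(P\mid Y_{i-1})=:D_0>d(P\mid Y_i).$$
The initial choice of $Z$ gives $D_0\le D$.

Finally, apply Lemma 2.6 at $X_i$. By Lemma 2.5(d), after $O(1)$ deletions the family is still independent of dimension $D_0$ over the new $Y_{i-1}$. The new $Y_0$ lies between the old $Y_0$ and the new $Y_{i-1}$, so the dimension over it is also $D_0$. The dimension over $Y_i$ has not increased. ∎

*Proof of Lemma 5.2.* Take the family of Lemma 5.3. Write $N(P),E(P)$ for the sets over $Y_{i-1}$; by Lemma 2.5(b) they equal those over $Y_0$. Write $N'(P),E'(P)$ for the sets over $Y_i$.

Move the witness $\xi$ to a closed set containing $Y_0$ and all the $N(P)$. Delete the patterns that meet $Y_0$. Also delete those for which a clause of $E(P)$ has an untrusted supporter in $Y_0$. This deletes $O(1)$ patterns. For the rest, $P\subseteq N(P)$ and
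$$\text{each clause of }E(P)\text{ is supported by }\xi|_{N(P)},\text{ by }\sigma,\text{ or by }\rho.\tag{2}$$

By Lemma 2.5(c), the sets
$$V=Y_{i-1}\cup\bigcup_PN(P),\qquad V'=Y_i\cup\bigcup_PN'(P)$$
are closed. Since $N(P)\subseteq Y_i\cup N'(P)$ and the sets $N'(P)$ are disjoint, we have $V\subseteq V'$ and $N'(P)\cap V\subseteq N(P)$. It follows that the clauses of $E''(P):=E'(P)\setminus E(P)$ are not inside $V$.

Let $\mu$ be a matching of the induced instance $V'/V$. From now on, ignore the $O(1)$ patterns for which $N(P)$ or $\mu(E''(P))$ meets $Y_i\setminus X_i$, keeping $V$, $V'$ and $\mu$ unchanged. At least $q$ patterns remain.

**The lower patterns.** Let $A(P)=N'(P)\setminus N(P)$. The matching $\mu$ sends each clause of $E''(P)$ into $A(P)$ or into $X_i\setminus V$. Augment the first part to a maximum matching $\mu_P$ of $E''(P)$ into $A(P)$.

Augmentation keeps matched clauses matched. So each clause missed by $\mu_P$ has its $\mu$-partner in $X_i\setminus V$. Call this variable, with its matching value, a *helper*. Put $N_1=N(P)\cap X_i$, and let $P^\downarrow$ consist of $\xi|_{N_1}$ and the helpers of $P$. These patterns are disjoint, have bounded size, and lie in $X_i\setminus X_{i-1}$.

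**Dimensions.** Suppose that $P$ has $h$ helpers. By the deficiency form of Hall's theorem, some $E_0\subseteq E''(P)$ has neighbourhood $A_0$ in $A(P)$ with $|E_0|-|A_0|=h$. Put $\alpha=\delta(Y_{i-1}\cup N_1)-\delta(Y_{i-1})$. Counting only the clauses of $E(P)\cup E_0$ gives
$$D_1\le\delta(Y_i\cup N(P)\cup A_0)-\delta(Y_i)\le(D_0-\alpha)+|A_0|-(1+\beta)|E_0|\le D_0-\alpha-h.$$
Therefore
$$d(P^\downarrow\mid Y_{i-1})\le\alpha+h\le D_0-D_1,\qquad d(P^\uparrow\mid Y_i)=D_1\le D-\beta.$$
If $P\not\subseteq X_i$, then $P\not\subseteq Y_i$, so $D_1\ge\beta$ by Lemma 2.5(a). This proves the claim about properness.

**Witnesses.** Let $\sigma^*$ be as in Definition 5.1, extended to cover $Y_i$.

For the lower family, use $\sigma^*$ on $Y_{i-1}$, $\xi$ on the sets $N(P)$, and the matching values of $\mu$ on $V'\setminus V$. By (2) and Lemma 2.5(c), this is a state on $V'$. It realizes every $P^\downarrow$.

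For the upper family, use $\sigma^*$ on $Y_i$. For each $P$ whose $P^\downarrow$ is realized, use $\xi$ on $N(P)\setminus X_i$ and the matching values of $\mu_P$ on $A(P)$. The domain is closed by Lemma 2.5(c). The clauses of $E(P)$ are satisfied by (2), and those of $E''(P)$ by $\mu_P$ or by a helper.

In both witnesses, an untrusted variable supports $O(1)$ clauses. For variables of $N(P)$ this is inherited from $\xi$. A matched variable supports one clause. An untrusted variable of $Y_{i-1}$, respectively $Y_i$, supports only clauses of $Y_{i-1}/X_{i-1}$, respectively $Y_i/X_i$, and there are $O(1)$ of these. Observation 3.2 restricts the lower core to $X_i$. ∎

## 6 The adversary

Suppose there is a refutation of size at most $2^s$, where $s=\lceil R^c\rceil$. For large $R$ we have $\log_2R\le s$. Put $q=s^{A_0}$, where the constant $A_0$ comes from Lemma 6.3. Fix the kernel $U_G$ and the list of Lemma 3.3 for every line $G$.

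### 6.1 The schedule

The adversary grows a rooted tree. Each node $v$ carries a state $(X_v,\sigma_v)$ extending that of its parent. The root carries the empty state. A node counts as its own ancestor and descendant.

The adversary also has a *current line* $G$, initially the empty DNF. It runs $\mathrm{Play}(s)$ from the root.

---

**$\mathrm{Play}(\ell)$, started at a node $p$.**

1. Let $K$ be the 5-closure of the union of $X_p$, the active variables of the inference deriving $G$, the kernels of its premises, and the heavy variables defined in Section 6.2.
2. Divide the step from $X_p$ to $K$ into one or more layers by Lemma 4.3. Add them below $p$ as a path of *fresh* nodes, with assignments chosen as in Section 6.3. The last node $a$ is the *top* of the call, and $K\setminus X_p$ is a *batch of level $\ell$*.
3. Replace $G$ by a premise killed by the state at $a$.
4. If $\ell>0$, run $\mathrm{Play}(\ell-1)$ from $a$. Let $u$ be the last node created. Give $a$ an *inherited* child $v$ with
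$$X_v=\mathrm{cl}_4(X_a\cup U_G),\qquad\sigma_v=\sigma_u|_{X_v},$$
where $G$ is the current line at this time. Call $u$ the *source* of $v$. Then run $\mathrm{Play}(\ell-1)$ from $v$.

---

In step 4, $X_u$ is 5-closed and contains $X_a\cup U_G$, so $X_v\subseteq X_u$. All node sets are 3-closed, and each node has at most one inherited child. A path from the root has $O(s^2)$ nodes, of which at most $s$ are inherited.

The sets $\mathrm{cl}_4(X_a\cup U_G)$, as $G$ ranges over all lines, are the *candidates* of the node $a$. They are known as soon as $a$ is created.

### 6.2 The remembered values come from few samples

A variable of $X_v$ is *born* at the fresh node that gave it its value in $\sigma_v$. At any time, let $I$ be the union of the sets $X_y\setminus X_{\mathrm{parent}(y)}$ over the inherited nodes $y$ on the path to the newest node.

For a top $a$, let $\mathcal T_a$ be the family of sets $W\setminus X_a$, where $W$ is a candidate of $a$. It has at most $2^s$ members. By Lemma 2.2(c), each has size at most $w:=2\max_G|U_G|/\beta=s^{O(1)}$. In particular $|I|\le sw$.

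For the top $a$ of a running call, and $\ell$ below the level of that call, give each $T\in\mathcal T_a$ the weight $2^{n_\ell(T)}$. Here $n_\ell(T)$ is the number of level-$\ell$ batches in which some variable of $T\cap I$ was born. A variable is *$(a,\ell)$-heavy* if the sets containing it have total weight more than $2^s$.

Step 1 of $\mathrm{Play}(\ell+1)$ includes the $(a,\ell)$-heavy variables for the tops $a$ of all enclosing calls. $\mathrm{Play}(0)$ includes no heavy variables.

**Lemma 6.1.** *At all times, the total weight for $(a,\ell)$ is at most $2^s(1+2sw)$.*

*Proof.* Start with all weights equal to 1. Take the level-$\ell$ batches created below $a$ in order of creation, and insert the variables of the current $I$ born in each. Inserting a batch raises the total weight by at most the sum, over its inserted variables $x$, of the weight of the sets containing $x$. It suffices to bound this weight by $2\cdot2^s$ for each $x$.

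Consider the level-$(\ell+1)$ call that directly contains the batch. The batch is disjoint from the set $K$ of that call, so $x$ was not heavy when the call began. If the top of that call is $a$ itself, all weights were 1 and the same holds.

When that call began, every surviving variable of an older level-$\ell$ batch was in $I$. Such batches can only lose variables afterwards. At most one other level-$\ell$ batch was created between then and the batch of $x$, and it at most doubles the weights. ∎

So there are at most $w(1+2sw)$ variables that are $(a,\ell)$-heavy. Every node set lies in the 5-closure of the variables added in step 1 by at most $s+1$ nested calls. All sets in the proof therefore have size $s^{O(1)}$, with an exponent independent of $c$. We choose $c$ small enough that this is at most $\sqrt R$.

**Corollary 6.2.** *The variables of any $X_v$ are born at $O(s^4)$ nodes.*

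*Proof.* Lemma 6.1 gives $n_\ell(T)\le2s$. Consider the moment just before an inherited child of $a$ is created, with new variables $T\in\mathcal T_a$. Each variable of $T$ lies in $I$ or in one of the at most $s+1$ batches on the path to the source. So $T$ comes from $O(s^2)$ batches, each consisting of $O(s)$ nodes. Sum over the inherited nodes on the path to $v$, and add its fresh nodes. ∎

### 6.3 Choosing the values

Let $C_{g+1}$ be the constant $C'$ of Lemma 5.2 for $C=C_g$, and put $D^{(g)}=t-g\beta$. We attach *entries* $(\mathcal P,\rho)$ to nodes. The entries of generation 0 are the pairs listed by Lemma 3.3, attached to the root.

Suppose that $(\mathcal P,\rho)$ is an entry of generation $g<t/\beta$ at a node $a$. Consider every choice of:

- a descendant $p$ of $a$;
- a *filter* $W$, which is an intersection of candidates of distinct nodes on the path from $a$ to $p$ (the empty intersection is the set of all variables);
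- a set $X''$ that is either a candidate of $p$ or the set of a fresh child of $p$.

Delete the patterns not inside $W$, and restrict $\rho$ to $W$. Take a largest $(C_{g+1},D^{(g)})$-splitting of the result at $(X_p,X'')$, required to be proper in the candidate case. Break ties by a fixed rule. This splitting depends on $\sigma_a$ and on the *sets* $X_p$ and $X''$, but on no other values.

In the candidate case, the lower family becomes an entry of generation $g+1$ at $p$. In the fresh case, it becomes a *challenge* for the fresh child. In both cases, if a child of $p$ with set $X''$ receives an assignment, the resulting upper family becomes an entry of generation $g+1$ at that child. Cores are as in Definition 5.1.

A challenge for a fresh node $y$ is specified by a generation-0 entry and boundedly many choices of $(p,W,X'')$, all along the path to $y$. So there are $2^{O(s^3)}$ challenges for $y$, and all are known before $\sigma_y$ is chosen. By Lemma 4.1 and a union bound, we can choose $\sigma_y$ so that:

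> **(S)** If a challenge for $y$ has at least $s^4$ patterns, all feasible over the parent's state, then $\sigma_y$ realizes a constant fraction of them.

This completes the description of the adversary.

### 6.4 Every test is passed

**Lemma 6.3.** *For $0\le g\le t/\beta$ there is a constant $A_g$ as follows. Let $(\mathcal P,\rho)$ be an entry of generation $g$ at $a$ that is a $C_g$-system over $(X_a,\sigma_a)$ of dimension at most $D^{(g)}$. Let $v$ be a descendant of $a$ such that $X_v$ contains all the patterns and $\sigma_v$ realizes $\rho$.*

*If $Q\ge s$ and $|\mathcal P|\ge Q^{A_g}$, then $\sigma_v$ realizes at least $Q$ patterns.*

*Proof.* We use downward induction on $g$. Empty patterns are always realized, so we may assume there are fewer than $Q$ of them and discard them. When $g=t/\beta$ the dimension is 0. By Lemma 2.5(a) the patterns then lie in a set of bounded size, so only $O(1)$ are nonempty. This settles the base case. Now let $g<t/\beta$.

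**Tracing a pattern back.** For a pattern $P$, put $v_0=v$ and let $z_l$ be the first node on the path to $v_l$ whose set meets $P$. If $z_l$ is inherited and $P\subseteq X_{z_l}$, let $v_{l+1}$ be its source and continue. Otherwise stop and put $J=l$. We call $z_0,\dots,z_J$ the *trace* of $P$.

Let $p_l$ be the parent of $z_l$. The source of $z_l$ is a descendant of $p_l$ created before $z_l$, and $P$ misses $X_{p_l}$. So $p_0,\dots,p_J$ lie in this order on the path from $a$ to $z_J$. The nodes $p_0,\dots,p_{J-1}$ are distinct, since each has only one inherited child.

The trace of $P$ is an initial segment of the trace of any single variable in $P\cap X_{z_J}$. The trace of a variable is determined by its birth node $b$. Indeed, either $b$ is on the path to $v_l$ and $z_l=b$, or $z_l$ is the first node on that path that is not an ancestor of $b$.

By Corollary 6.2 there are therefore at most $s^7$ traces. Keep the patterns that have the most common one.

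**Splitting.** These patterns lie in $X_{z_0}\cap\dots\cap X_{z_{J-1}}$. Restrict the core to this set by Observation 3.2; if $J=0$, leave it unchanged. Apply Lemma 5.2 to the path from $a$ to $z_J$.

For any constant $A$, if $A_g$ is large enough, we get a splitting with $Q^A$ patterns at $(X_p,X_y)$. Here $y$ is a node of this path and $p$ is its parent.

If $y$ is inherited, the splitting is proper. Indeed, either $y\ne z_J$ and the patterns miss $X_y$, or $y=z_J$ and the trace stopped because they are not inside $X_y$.

**Passing to a splitting chosen in advance.** The splitting just found was chosen with hindsight, so we replace it. Let $j$ be the number of indices $l<J$ for which $p_l$ is an ancestor of $p$, and put
$$W=\bigcap_{l<j}X_{z_l}.$$
This is a filter for the path from $a$ to $p$. Our splitting consists of patterns inside $W$, and it remains a splitting for the larger core $\rho|_W$. So the splitting fixed in Section 6.3 for $(p,W,X_y)$ also has at least $Q^A$ patterns. We use that one from now on.

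The node $y$ is an ancestor of $v_j$. If $j=J$, this is because $y$ is an ancestor of $z_J$. If $j<J$, it is because $y$ is an ancestor of $p_j$.

Also, $\sigma_{v_l}$ and $\sigma_{v_{l+1}}$ agree on $X_{z_l}$ for each $l<j$. Hence $\sigma_{v_j}$ assigns every variable of $W\cap X_v$ and agrees there with $\sigma_v$. In particular it realizes $\rho|_W$, so it can serve as $\sigma^*$ in Definition 5.1.

**The two halves.** The lower family is therefore a system over the state at $p$. Its patterns lie in $X_y$, and $\sigma_y$ realizes its core. We claim that, for $A$ large enough, $\sigma_y$ realizes at least $Q^{A_{g+1}}$ of its patterns.

If $y$ is fresh, this follows from (S), since the patterns of a system are feasible. If $y$ is inherited, the lower family is an entry of generation $g+1$ and dimension at most $D^{(g+1)}$, and the induction hypothesis applies with target $y$.

The upper family is then an entry at $y$ of generation $g+1$, with at least $Q^{A_{g+1}}$ patterns. It is a $C_{g+1}$-system of dimension at most $D^{(g+1)}$. By induction with target $v_j$, the assignment $\sigma_{v_j}$ realizes $Q$ of its patterns.

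For each of these, $\sigma_{v_j}$ realizes both $P^\downarrow$ and $P^\uparrow$, and hence $P$. Since $P\subseteq W\cap X_v$, so does $\sigma_v$. ∎

The constants $A_g$ depend only on $k,t,\gamma$, so the choice $q=s^{A_0}$ is not circular.

*Proof of Theorem 1.3.* We show that the state at the newest node always kills the current line. This holds initially, since the empty DNF has no terms. By Observation 2.4, the current line is never an input clause or an axiom, and steps 1–3 can be carried out and preserve the property.

Consider step 4. The state at the source $u$ kills $G$, so its restriction $\sigma_v$ realizes no term of $G$. Suppose that $(X_v,\sigma_v)$ does not kill $G$. Since $U_G\subseteq X_v$, Lemma 3.3 gives a generation-0 entry that is a $C_0$-system with $s^{A_0}$ patterns inside $X_v$. The assignment $\sigma_v$ realizes its core and none of its patterns. This contradicts Lemma 6.3 with $Q=s$, applied to the tree built so far.

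So $\mathrm{Play}(s)$ runs to completion. It executes step 3 exactly $2^{s+1}-1$ times, and each execution moves to an earlier line. The refutation has at most $2^s$ lines, a contradiction. ∎

## References

- [ABE02] A. Atserias, M. L. Bonet, J. L. Esteban. Lower bounds for the weak pigeonhole principle and random formulas beyond resolution. *Inf. Comput.*, 2002.
- [Ale11] M. Alekhnovich. Lower bounds for $k$-DNF resolution on random 3-CNFs. *Comput. Complexity*, 2011.
- [AOW15] S. Allen, R. O'Donnell, D. Witmer. How to refute a random CSP. *FOCS*, 2015.
- [AR03] M. Alekhnovich, A. Razborov. Lower bounds for polynomial calculus: non-binomial case. *Proc. Steklov Inst. Math.*, 2003.
- [BBG+17] P. Bennett, I. Bonacina, N. Galesi, T. Huynh, M. Molloy, P. Wollan. Space proof complexity for random 3-CNFs. *Inf. Comput.*, 2017.
- [Ben01] E. Ben-Sasson. *Expansion in Proof Complexity*. PhD thesis, Hebrew University, 2001.
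- [BG03] E. Ben-Sasson, N. Galesi. Space complexity of random formulae in resolution. *Random Struct. Algorithms*, 2003.
- [BKPS02] P. Beame, R. Karp, T. Pitassi, M. Saks. The efficiency of resolution and Davis–Putnam procedures. *SIAM J. Comput.*, 2002.
- [BS80] J. Bentley, J. Saxe. Decomposable searching problems I. *J. Algorithms*, 1980.
- [BW01] E. Ben-Sasson, A. Wigderson. Short proofs are narrow: resolution made simple. *J. ACM*, 2001.
- [Car26] G. Carenini. Random 3-CNF formulas are hard for $k$-DNF resolution up to $k=O(\sqrt{\log n})$. ECCC TR26-158, 2026.
- [CS88] V. Chvátal, E. Szemerédi. Many hard examples for resolution. *J. ACM*, 1988.
- [dRNRS25] S. de Rezende, J. Nordström, K. Risse, D. Sokolov. Exponential resolution lower bounds for weak pigeonhole principle and perfect matching formulas over sparse graphs. *TheoretiCS*, 2025.
- [ES73] P. Erdős, J. Selfridge. On a combinatorial game. *J. Combin. Theory A*, 1973.
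- [FO07] U. Feige, E. Ofek. Easily refutable subformulas of large random 3CNF formulas. *Theory Comput.*, 2007.
- [HMX21] J.-T. Hsieh, S. Mohanty, J. Xu. Certifying solution geometry in random CSPs: counts, clusters and balance. arXiv, 2021.
- [Hru93] E. Hrushovski. A new strongly minimal set. *Ann. Pure Appl. Logic*, 1993.
- [Kra01] J. Krajíček. On the weak pigeonhole principle. *Fund. Math.*, 2001.
- [Raz04] R. Raz. Resolution lower bounds for the weak pigeonhole principle. *J. ACM*, 2004.
- [Razb04] A. Razborov. Resolution lower bounds for perfect matching principles. *J. Comput. Syst. Sci.*, 2004.
- [Rob17] A. Roberts. Tree matchings. *J. Graph Theory*, 2017.
- [SBI04] N. Segerlind, S. Buss, R. Impagliazzo. A switching lemma for small restrictions and lower bounds for $k$-DNF resolution. *SIAM J. Comput.*, 2004.
- [SS25] A. Sofronova, D. Sokolov. A lower bound for $k$-DNF resolution on random CNF formulas via expansion. *CCC*, 2025.
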